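# Solitary waves in diatomic Fermi–Pasta–Ulam–Tsingou lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that diatomic FPUT lattices carry exponentially localized solitary waves at infinitely many mass ratios. For the Toda force and every supersonic speed, we determine all small mass ratios at which the monatomic soliton survives. They form a sequence with $\mu_n^{-1/2}=n+\frac1{12}+o(1)$. This proves a conjecture of Vainchtein, Starosvetsky, Wright and Perline, together with its converse. For the force $r+r^2$ we construct infinitely many families of high-speed solitary waves whose mass ratios accumulate at zero.

## 1. Introduction

Consider the lattice
$$m_j\ddot y_j=F(r_j)-F(r_{j-1}),\qquad r_j=y_{j+1}-y_j,$$
where $m_j=1$ for odd $j$ and $m_j=\mu$ for even $j$. A traveling wave of speed $c$ has the form
$$r_{2k}=(\rho+w)(k-ct/2),\qquad r_{2k-1}=(\rho-w)(k-ct/2).$$
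It is a *solitary wave* if $(\rho,w)$ is real, nonzero and exponentially decaying.

**Previous results.** Every such wave resonates with the optical band, and the known existence theorems allow a periodic ripple at infinity. Hoffman and Wright [1] constructed waves of this kind, called nanopterons, for $F=r+r^2$, near-sonic speeds and an open set of small $\mu$. The long-wave limit is treated in [2, 3, 4] and the equal-mass limit in [5].

Vainchtein, Starosvetsky, Wright and Perline [6] conjectured that, for the Toda force, the ripple vanishes at a sequence of mass ratios tending to zero. Formal asymptotics [7, 8] and numerics [9] support the existence of such "anti-resonances", also for $F=r+r^2$. Hoffman and Wright remark that their method seems insufficient to prove it. In 2026, both existence and nonexistence of solitary waves in dimers were still listed as open [10]. Existence is known for the mass-in-mass lattice, whose resonators are linear [11]. Related results for fourth-order ODEs appear in [12, 13].

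**New results.** Write $\|f\|=\sup_{x\in\mathbb R}e^{b|x|}|f(x)|$, and let $C_b$ be the corresponding space of continuous functions.

**Theorem A.** *Let $F(r)=e^r-1$ and $c>\sqrt2$. Define $\kappa>0$ by $c=\sqrt2\sinh\kappa/\kappa$, and let*
$$\rho_0=\log(1+\sinh^2\kappa\,\operatorname{sech}^2\kappa x)$$
*be the Toda soliton. Fix $0<b\le\kappa/100$. There are $\delta,\mu_*>0$ and a sequence $(\mu_n)_{n\ge n_0}$ with*
$$\mu_n^{-1/2}=n+\tfrac1{12}+o(1)$$
*such that the following holds for $0<\mu<\mu_*$. A solitary wave of speed $c$ with $\|\rho-\rho_0\|+\|w\|\le\delta$ exists if and only if $\mu$ is one of the $\mu_n$. This wave is unique up to translation. When centered, $\rho$ is even, $w$ is odd, and $\|\rho-\rho_0\|+\|w\|=O(\mu)$.*

The force $1-e^{-r}$ is equivalent under $y\mapsto-y$.

**Theorem B.** *Let $F(r)=r+r^2$. There are disjoint compact intervals $J_n\subset(0,1)$ tending to $0$, and speeds $c_n$, such that for every $c\ge c_n$ there is a solitary wave of speed $c$ for some $\mu\in J_n$.*

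Theorem B does not cover a fixed near-sonic speed, and the nonexistence statement in Theorem A concerns a fixed neighborhood of the soliton.

**Method.** We reduce both problems to a scalar equation $I=0$. In the Toda case $I$ is exponentially small. We compute it from an inner equation near a complex singularity, an idea going back to Lazutkin and to Kruskal and Segur. The lattice shifts prevent us from comparing stable and unstable solutions on sectors, as is usually done. Instead we use degree theory to construct one solution on a whole strip, with a forcing that absorbs its radiation. For Theorem B, a positivity argument in the spirit of Pringsheim's theorem shows that $I$ changes sign infinitely often.

We use the Liouville–Green (LG) approximation [14], Leray–Schauder degree and Borsuk's theorem [15], and one existence result for monatomic waves, stated in Section 2.

## 2. Reduction to a scalar equation

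Put
$$v=\frac{c^2}2,\qquad\lambda^2=\frac{4(1+1/\mu)}v,\qquad P=\frac{F(\rho+w)+F(\rho-w)}2,\qquad Q=\frac{F(\rho+w)-F(\rho-w)}2 .$$
Let $\Delta f=f(\cdot+1)-2f+f(\cdot-1)$ and $\nabla f=f(\cdot+1)-f(\cdot-1)$. The traveling wave equations are
$$v\rho''=\Delta P-\nabla Q,\qquad w''+\lambda^2Q=(\nabla P-\Delta Q)/v.\tag{2.1}$$
Let $\Lambda$ be convolution with $(1-|x|)_+$, and let $Jf(x)=\int_{-1}^1\int_{-\infty}^{x+t}f(x')\,dx'\,dt$. Then $(\Lambda f)''=\Delta f$ and $(Jf)''=\nabla f$. The operator $J$ is bounded on the mean-zero functions in $C_b$, and it maps odd functions to even ones.

We perturb from a solution of $v\rho_0=\Lambda F(\rho_0)$ in two cases.

* **Toda case.** Here $\rho_0$ is as in Theorem A and $v=\sinh^2\kappa/\kappa^2$.
* **Homogeneous case.** Here $F=r^2$ and $v=b=1$. By Stefanov and Kevrekidis [16], the equation $\rho_0=\Lambda\rho_0^2$ has a smooth, positive, even solution that is nonincreasing on $(0,\infty)$ and tends to zero.

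Set $u=F'(\rho_0)>0$, $g=\nabla F(\rho_0)/v$, $\rho=\rho_0+\eta$ and $N=P-F(\rho_0)-u\eta$. For localized solutions, (2.1) becomes
$$\mathcal H\eta:=v\eta-\Lambda(u\eta)=\Lambda N-JQ,\qquad w''+\lambda^2uw=g+f,\tag{2.2}$$
where
$$f=v^{-1}\big(\nabla(u\eta+N)-\Delta Q\big)-\lambda^2(Q-uw).$$

**Lemma 1.** *In both cases, $\mathcal H$ is Fredholm of index zero on $C_b$, with kernel spanned by $\rho_0'$. In particular it is invertible on even functions.*

*Proof.* The operator $v-u(\infty)\Lambda$ is invertible by a Neumann series, and the rest of $\mathcal H$ is compact. For the kernel we use the Gantmacher–Krein argument (compare [17]).

The operator $\mathcal S=v^{-1}\sqrt u\,\Lambda\sqrt u$ is nonnegative on $L^2$, and its essential spectrum lies below $1$. It has the eigenfunction $\sqrt u\rho_0'$ with eigenvalue $1$. By the Perron–Frobenius theorem its top eigenvalue $\nu_0$ is simple, with a positive even eigenfunction $e_0$. Let $\nu_1\ge1$ be the next eigenvalue, with eigenfunction $e_1$.

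The tent function is log-concave, so $\mathcal S\wedge\mathcal S$ has a nonnegative kernel on the connected set $\{x_1<x_2\}$. This kernel is positive near the diagonal, hence irreducible. So $\nu_0\nu_1$ is a simple eigenvalue of $\mathcal S\wedge\mathcal S$, and $e_0\wedge e_1$ has a strict sign almost everywhere. Thus $\nu_1$ is simple and $e_1/e_0$ is strictly monotone. It follows that $e_1$ is odd and has one sign on $(0,\infty)$. It is therefore not orthogonal to $\sqrt u\rho_0'$, so $\nu_1=1$. ∎

Let $\gamma$ and $k(x,\cdot)$ solve $y''+\lambda^2uy=0$, with data $(0,\lambda u(0)^{1/4})$ at $0$ and $(0,1)$ at $x$, respectively. For odd $f\in C_b$ define
$$\iota(f)=\int_{\mathbb R}\gamma f,\qquad\chi=\frac{(1-x^2)_+\gamma}{\iota((1-x^2)_+\gamma)},\qquad\mathcal Gf(x)=\int_x^\infty k(x,x')\big(f-\iota(f)\chi\big)(x')\,dx'.$$
Green's identity gives $\mathcal Gf(0)=0$, so $\mathcal Gf$ is odd. The equation $w''+\lambda^2uw=f$ has an odd solution in $C_b$ exactly when $\iota(f)=0$, and then $w=\mathcal Gf$.

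We will solve
$$\eta=\mathcal H^{-1}(\Lambda N-JQ),\qquad w=\mathcal G(g+f)\tag{2.3}$$
for even $\eta$ and odd $w$. The solution satisfies (2.2) exactly when
$$I(\lambda):=\iota(g+f)=0 .$$

## 3. The Toda case on the real line

In Sections 3–6, $\kappa$ and $b$ are fixed and $\lambda$ is complex, with $|\operatorname{Im}\lambda|\le b/2$ and $\operatorname{Re}\lambda$ large. In inequalities, $\lambda$ stands for $|\lambda|$. We have
$$u=\frac{\cosh\kappa(z+1)\cosh\kappa(z-1)}{\cosh^2\kappa z},\qquad Q=ue^\eta\sinh w,\qquad N=u(e^\eta\cosh w-1-\eta).$$
Put
$$\omega=\sqrt u,\qquad\zeta(z)=\int_0^z\omega,\qquad Y=\frac\pi{2\kappa},\qquad\alpha=\frac{\pi\sqrt v}2,\qquad u_1=2\kappa\coth\kappa .$$
On the real line, the LG approximation gives
$$\gamma=u^{-1/4}\sin\lambda\zeta+O(\lambda^{-1}e^{b|x|/2}),\qquad|k(x,x')|\lesssim\lambda^{-1}e^{b|x-x'|/2}.\tag{3.1}$$
Hence $\iota$ and $\chi$ are uniformly bounded and $\|\mathcal G\|\lesssim\lambda^{-1}$. With $w_1=g/(\lambda^2u)$ we get $\mathcal Gg=w_1-\mathcal Gw_1''=O(\lambda^{-2})$.

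In a fixed small ball, the first equation of (2.3) defines a holomorphic Lipschitz map $\eta(w)$ with $\eta(0)=0$. On the ball $\|w\|\le\lambda^{-3/2}$, the resulting map $f(w)$ satisfies $f(0)=0$ and
$$\|f(w)-f(\tilde w)\|\lesssim\lambda^{1/2}\|w-\tilde w\|.\tag{3.2}$$
So (2.3) has a unique solution in this ball, and that solution is $O(\lambda^{-2})$. The function $I$ is holomorphic, and it is real for real $\lambda$.

**Theorem C.** *There is an absolute constant $\beta>0$ such that, uniformly as $\operatorname{Re}\lambda\to\infty$,*
$$I(\lambda)=-\frac{4\beta}{\sqrt\pi}\,u_1^{1/6}\lambda^{5/6}e^{-\lambda Y}\Big(\sin\big(\alpha\lambda-\tfrac\pi{12}\big)+o(1)\Big).$$

We prove this in Sections 4–6.

*Proof of Theorem A.* By Rouché's theorem, for large $\operatorname{Re}\lambda$ the function $I$ has exactly one zero near each zero of the sine, and no others. These zeros are simple, and they are real by conjugation symmetry. Since $\alpha\lambda=\pi\sqrt{1+1/\mu}$, this gives the $\mu_n$ and their waves.

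Conversely, let $(\rho,w)$ be a solitary wave with $\|\eta\|+\|w\|\le\delta$. Set
$$R_0=(\nabla P-\Delta Q)/v,\qquad\mathcal E=\tfrac12w'^2+\lambda^2e^\rho(\cosh w-1).$$
By (2.1), $\rho'$ and $R_0$ are bounded in $C_b$, and
$$|\mathcal E'|\le|\rho'|\mathcal E+|R_0|\sqrt{2\mathcal E},\qquad|(\mathcal E-R_0w)'|\le|\rho'|\mathcal E+|R_0'w|.$$
Integrate from $\pm\infty$ and use Gronwall's inequality. The first estimate gives $\|w'\|\lesssim1$, and hence $\|R_0'\|\lesssim1$. The second then gives $\lambda^2\|w\|^2\lesssim\|w\|$.

Translate by $O(\delta)$ so that $\int\eta\rho_0'=0$. Integrating the second equation of (2.1) gives $\int Q=0$. So Lemma 1 yields $\|\eta\|\lesssim\|w\|\lesssim\lambda^{-2}$ when $\delta$ is small.

The pair $(\tilde\eta,\tilde w)=(\eta(-x),-w(-x))$ has the same properties. Lemma 1 gives $\|\eta-\tilde\eta\|\lesssim\|w-\tilde w\|$. Integrating the second equation of (2.2) from $\pm\infty$ with (3.1) then gives $\|w-\tilde w\|\lesssim\lambda^{-1}\|w-\tilde w\|$. Thus the wave is symmetric. It is therefore the solution of (2.3), and $I(\lambda)=0$. ∎

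*Remark.* These waves do not depend on the exact form of the force. For fixed $n$, a $C^1$-small change of $F$ that keeps $F(0)=0$ is a small Lipschitz perturbation of the contraction (2.3). The sign change of $I$ persists, so there is a solitary wave at a nearby mass ratio.

## 4. The inner equation

**Lemma 2.** *Let $\theta\in[0,1]$. Suppose $W$ is holomorphic in $\operatorname{Im}\tau<0$ and solves*
$$W''+\tau\sinh W=\theta\tau^{-2}.\tag{4.1}$$
*Suppose that $\tau\sinh W$ is bounded on bounded sets, so that $W+\theta\log\tau$ is $C^1$ up to the boundary. Suppose also that $W\to0$ at infinity and that $|\operatorname{Im}W|\le2$ on the negative axis. Then $W$ is determined by $\theta$, and the following hold with an absolute constant $C_0$.*

1. *$|\operatorname{Im}W|\le\pi/3$ for $-\pi\le\arg\tau\le-\pi/3$.*
2. *$|W+\theta\log\tau|\le C_0$ for $|\tau|\le1$, and $|W|\le C_0|\tau|^{-1/4}$ for $|\tau|\ge1$.*
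3. *As $\tau\to+\infty$,*
$$\tau^{1/4}e^{\frac{2i}3\tau^{3/2}}W\to\Theta_\theta:=\pi^{-1/2}\beta_\theta e^{-7\pi i/12},$$
*where $\beta_\theta>0$ if $\theta>0$.*

*Proof.* We use the values $\mathrm{Ai}(0)=0.355028\ldots$, $\mathrm{Ai}(1)=0.135292\ldots$ and $\mathrm{Ai}'(1)=-0.159147\ldots$. Put $\mathsf a=-\mathrm{Ai}'/\mathrm{Ai}$. Since $\mathrm{Ai}'(\sigma)^2-\sigma\mathrm{Ai}(\sigma)^2=\int_\sigma^\infty\mathrm{Ai}^2$, we have $\mathsf a'=\mathsf a^2-\sigma\ge0$ on $[0,\infty)$.

**Step 1: uniqueness and symmetry.** Equation (4.1) keeps its form in the variable $s=e^{2\pi i/3}\tau$. In the variable $\sigma=e^{i\pi/3}\tau$ it reads
$$W_{\sigma\sigma}=\sigma\sinh W+\theta\sigma^{-2}.$$
Let $\Sigma=\{|\arg s|\le\pi/3\}$. Its edges are $\tau<0$ and $\sigma>0$.

The difference $D$ of two such solutions on $\Sigma$ is bounded, and $(|D|^2)''\ge\sigma|D|^2$ for large positive $\sigma$. Hence $|D|^2\lesssim\mathrm{Ai}(\sigma)$ there. As a function of $s^{3/2}$, $D$ is bounded and holomorphic in a half-plane, and it decays exponentially along a boundary ray. Its logarithmic integral diverges, so $D=0$. This proves uniqueness. Applied to $W(s)$ and $\overline{W(\bar s)}$, it shows that $W$ is real for $s>0$. If $\theta=0$ then $W=0$, so assume $\theta>0$.

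**Step 2: the edge of $\Sigma$.** For $\sigma>0$ let $B=-\operatorname{Im}W$. Then $|B|\le2$ by symmetry, and
$$B''=\sigma\cosh(\operatorname{Re}W)\sin B,\qquad B(0)=\theta\pi/3,\qquad B(\infty)=0.$$
By the maximum principle, $B$ is positive, convex and decreasing. This gives assertion 1.

The function $B_1=4\arctan\big(\tan\frac\pi{12}\cdot\mathrm{Ai}/\mathrm{Ai}(0)\big)$ satisfies $B_1(0)=\pi/3$. It also satisfies $B_1''\le\sigma\sin B_1$, because $\mathsf a^2\ge\sigma$. Since sine is increasing on $[0,\pi/3]$, we get $B\le B_1$.

**Step 3: bounds in $\Sigma$.** Cauchy's formula in the variable $s^3$, followed by two integrations by parts, gives
$$W=\frac1\pi\int_0^\infty\frac{B(\sigma)\,d(\sigma^3)}{\sigma^3+s^3}=\int_0^\infty\varphi(\sigma/s)\,dn(\sigma),\qquad\varphi(x)=\frac13\int_0^1\log(1+x^3t^3)\,dt.$$
Here $dn=\frac3\pi\sigma B''\,d\sigma$ is a positive measure of mass $\theta$. Inserting the large-$s$ behavior in (4.1) gives $\int\sigma^3dn=12\theta$.

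We have $|\varphi(x)|\le C_0|x|^3$ and $\operatorname{Re}\varphi(x)\le\frac13\log(1+|x|^3/4)$. For a lower bound, let $j(r)=-\int_0^r\log|1-t^3|\,dt$. The power series gives $j(r)\le0.47r^4$ for $r\le1$. Since $t^3-1\ge3(t-1)$, we also have
$$j(1+r)\le0.47+r(1-\log3r)\le0.47+\min\big(\tfrac13,\ \tfrac13e^{-1.2}+1.2r\big).$$
So $\operatorname{Re}\varphi(x)\ge-j(|x|)/(3|x|)\ge-\min(0.27,\,0.2|x|)$. Jensen's inequality now yields
$$|W|\le C_0|s|^{-3},\qquad-\min(0.27,\,0.46/|s|)\le\operatorname{Re}W\le\tfrac13\log(1+3|s|^{-3}).\tag{4.2}$$
In particular, $|\operatorname{Re}W|\le S(\sigma)$ on $\Sigma\cap\{|s|\ge\sigma\}$, where
$$S(\sigma)=\frac1{2\sigma}\quad(\sigma\ge1),\qquad S(\sigma)=\log\frac{4^{1/3}}\sigma\quad(0<\sigma<1).$$

**Step 4: the remaining sector $0\le\arg\sigma\le\pi/3$.** Put $W^*(\sigma)=\overline{W(\bar\sigma)}$, $D=W-W^*$ and $t=\frac23\sigma^{3/2}$. The function $W^*$ obeys (4.2), and
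$$(t^{1/3}D_t)_t=2t^{1/3}\cosh(W^*+D/2)\sinh(D/2).\tag{4.3}$$
Where $|t|\ge1$ and $D$ is bounded, this gives
$$(t^{1/6}D)_{tt}=\big(1+O(|t|^{-2}+|D|^2)\big)\,t^{1/6}D.\tag{4.4}$$
For real $t$ we have $D=-2iB\ne0$, and the error term is integrable. Hence $D\sim-2i\beta_\theta\mathrm{Ai}(\sigma)$ and $D_t\sim-D$, where by Step 2
$$0<2\beta_\theta\le8\tan\tfrac\pi{12}/\mathrm{Ai}(0)<6.04.$$
Integrating (4.4) over vertical segments extends these asymptotics to each horizontal line in the $t$-plane.

Integrate (4.3) leftward along such a line. If $t'$ lies to the right of $t$, then $|t'/t|\le\operatorname{Re}t'/\operatorname{Re}t$. By Volterra comparison, $|D(t)|\le\mathcal D(\sigma(\operatorname{Re}t))$ for any positive decreasing $\mathcal D$ such that $(\mathcal D,\mathcal D')\sim6.04(\mathrm{Ai},\mathrm{Ai}')$ and
$$\mathcal D''\ge2\sigma\cosh(S+\mathcal D/2)\sinh(\mathcal D/2).$$
For $\mathcal D=4\operatorname{artanh}a$ with $0<a<1$, this inequality holds if
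$$\min\big(a''/a,\ (a'/a)^2\big)\ge\sigma\big(\cosh S+\min(1,2a)\sinh S\big).\tag{4.5}$$

For $\sigma\ge1$ take
$$a=1.51\,\mathrm{Ai}(\sigma)\exp\int_\sigma^\infty\psi,\qquad\psi=0.064\,\sigma^{-3/2}+0.12\,e^{1-\sigma}.$$
Then $a\le0.262\,e^{1-\sigma}$ and $\mathsf a\ge1.176$. The left side of (4.5) is at least $\sigma+2\mathsf a\psi\ge\sigma+0.128/\sigma+0.28e^{1-\sigma}$. The right side is at most $\sigma+0.128/\sigma+1.043a$. So (4.5) holds.

For $\sigma\le1$, continue $a$ as the $C^1$ solution of $a''=4^{1/3}a$. Since $1.36<-a'(1)/a(1)<1.361$, the conserved quantity $a'^2-4^{1/3}a^2$ is positive, and (4.5) holds again. Finally,
$$a(0)\le0.262\cosh2^{1/3}+0.357\cdot2^{-1/3}\sinh2^{1/3}<0.96.$$

Thus $|D|\le C_0e^{-\operatorname{Re}t}$ throughout the sector. The Volterra equation for (4.4) on horizontal half-lines improves this to $|D|\le C_0|t|^{-1/6}e^{-\operatorname{Re}t}$ for $|t|\ge1$. The integral of the error term over the half-line then tends to zero as $|t|\to\infty$. So $D\sim-2i\beta_\theta\mathrm{Ai}(\sigma)$ uniformly in the sector. This gives assertion 3 and the second bound in assertion 2.

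For $|\tau|\le2$ we have shown that $|W|\le C_0+\log^+(1/|\tau|)$. So $(W+\theta\log\tau)''=-\tau\sinh W$ is bounded there by an absolute constant. This gives the first bound in assertion 2. ∎

Section 5 produces a solution with $\theta=1$. We set $\beta=\beta_1$.

## 5. A solution in a complex strip

### 5.1 Geometry and weights

Write $x=\operatorname{Re}z$, $z_0=iY$ and $z_1=1+iY$. Near $z_0$ we have $u=-v(z-z_0)^{-2}+O(1)$. Near $z_1$ we have
$$u\sim u_1(z-z_1),\qquad g=(z-z_1)^{-2}+O(1).$$
Set
$$h=Y-|\lambda|^{-1},\qquad\varepsilon=(u_1|\lambda|^2)^{-1/3},\qquad L=\kappa^{-1}\log|\lambda|.$$
Let $\mathbb S=\{|\operatorname{Im}z|\le h\}$ and $\Gamma=\mathbb R+ih$. Let $d_0$ and $d_1$ be the distances to $\{\pm iY\}$ and $\{\pm1\pm iY\}$, each truncated at $1$. On $\mathbb S$ we have $|u|\asymp d_1/d_0^2$ and $d_0d_1\gtrsim\lambda^{-1}$. Define the weights
$$p=\min(e^{b|x|},e^{2bL-b|x|}),\qquad m=(\varepsilon/d_1)^{1/4}d_0^2\,p.$$
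Note that $p\le\lambda^{1/100}$ and $e^{-b|x|}\le p\le\lambda^{1/50}e^{-b|x|}$.

Each of $d_0$, $d_1$, $\varepsilon+d_1$ and $p$ is uniformly comparable to the modulus of a zero-free holomorphic function on $\mathbb S$. For $d_0$ use $(z^2+Y^2)/(z^2+4Y^2)$. For $d_1$ use the product of its shifts by $\pm1$. For $\varepsilon+d_1$ replace $Y$ by $Y+\varepsilon$ in the numerators. For $p$ use $\cosh bz/(1+e^{-2bL}\cosh2bz)$. So the maximum principle carries bounds by products of powers of these weights from $\partial\mathbb S$ to $\mathbb S$.

For $x\ge0$ and $0\le\operatorname{Im}z<Y$ we have $\operatorname{Im}u\le0$, and therefore
$$-\pi/2\le\arg\omega\le0.\tag{5.1}$$
Also $\omega(z_0+\xi)=-iq(\xi)/\xi$, where $q$ is even, analytic and positive on $[-\frac12,\frac12]$, with $q(0)=\sqrt v$. It follows that
$$-\operatorname{Im}\omega\gtrsim x/d_0^2\qquad\text{on }\Gamma\cap\{0\le x\le\tfrac12\}.\tag{5.2}$$
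As $x\to+\infty$ we have $\zeta=z+\zeta_\infty+O(e^{-2\kappa x})$ with $\zeta_\infty$ real. On the ray $z_1+\mathbb R_+$ we have $0\le\omega\le1$. Hence $\operatorname{Im}\zeta(z_1)=Y$, and
$$|e^{i\lambda(\zeta(z')-\zeta(z))}|\lesssim e^{b|x'-x|/2}\qquad(z,z'\in\Gamma,\ x,x'\ge1).\tag{5.3}$$
The form $\omega\,dz$ is imaginary on the segments $(0,z_0)$ and $(z_0,z_1)$, and a small quarter circle around $z_0$ contributes $\pi\sqrt v/2$. Thus
$$\zeta_1:=\zeta(z_1)=\alpha+iY.$$

Let $X$ be the space of functions continuous on $\mathbb S$ and holomorphic inside, with finite norm $\sup_{\mathbb S}e^{b|x|}|\cdot|$. Put $[\phi]=\sup_{\mathbb S}d_0d_1e^{b|x|}|\phi|$.

**Lemma 3.** *If $\phi\in X$ is even, then $\eta=\mathcal H^{-1}\phi$ extends to an element of $X$, and $[\eta]\lesssim[\phi]\log\lambda$.*

*Proof.* Assume $[\phi]=1$. On $\mathbb R$ let $\Phi(x)=\int_x^\infty(t-x)(u\eta)(t)\,dt$. Then $|\Phi|+|\Phi'|\lesssim e^{-bx}$, and
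$$v\eta=\phi+\Delta\Phi,\qquad v\Phi''=u(\phi+\Delta\Phi).$$
The second equation is a linear ODE for the sequence $(e^{bj}\Phi(z+j))_j\in\ell^\infty$. It continues $\Phi$, and hence $\eta$, to $\mathbb S$.

Take $|x|\le\frac12$ and $\operatorname{Im}z\ge0$. The coefficients of the ODE are bounded outside a fixed small disc of radius $r_0$ about $z_0$. Inside the disc, put $r=|z-z_0|$ and $\Psi=\sup_{j\ne0}e^{bj}|\Phi(z+j)|$. Then
$$\Phi''-\frac{2\Phi}{(z-z_0)^2}=O\big(|\Phi|+r^{-2}\Psi+r^{-3}\big),\qquad e^{bj}\Phi''(z+j)=O\big(|\Phi|+\Psi+r^{-1}\big)\quad(j\ne0).$$
Integrate radially inward, using the homogeneous solutions $r^2$ and $r^{-1}$. The quantity $n=r|\Phi|+\Psi$ satisfies $n(r)\lesssim1+\log(r_0/r)+\int_r^{r_0}n$. Hence $n\lesssim\log\lambda$. The formula for $\eta$ and its evenness finish the proof. ∎

### 5.2 The forced problem

Let $G(z)=\pi^{-1/2}e^{-z^2}$. For $A=(A_+,A_-)\in\mathbb C^2$ put
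$$B_\pm(z)=\lambda A_\pm e^{-\lambda Y}e^{\mp i\lambda(z+\zeta_\infty)}G(z-L),\qquad B_A(z)=\sum_\pm\big(B_\pm(z)-B_\pm(-z)\big).$$
This forcing will absorb the radiation near $x=\pm L$. Let
$$f_*=f+\lambda^2u(\sinh w-w)=v^{-1}\big(\nabla(u\eta+N)-\Delta Q\big)-\lambda^2(e^\eta-1)u\sinh w.$$
For $\theta\in[0,1]$ and $\nu\in(0,b]$, consider the following system for $(\eta,w,A)\in X_{\rm even}\times X_{\rm odd}\times\mathbb C^2$:
$$\begin{aligned}\mathcal H\eta&=\theta\operatorname{sech}(\nu z)\,(\Lambda N-JQ),\\ w''+\lambda^2u\sinh w&=R:=\theta\big(g+\operatorname{sech}(\nu z)f_*\big)+B_A,\\ w(ih)&=0.\end{aligned}\tag{5.4}$$
The factor $\operatorname{sech}(\nu z)$ serves only to give compactness. Let $\Omega$ be the bounded, open, symmetric neighborhood of zero defined by these four conditions:

* (a) $\sup_\Gamma\big(|w|-\log^+(\varepsilon/d_1)\big)/\min(1,m)<K$;
* (b) $|\operatorname{Im}w|<2$ on $\Gamma\cap\{|x|\le1\}$;
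* (c) $[\eta]<\lambda^{-1.85}$;
* (d) $|A_\pm|<K\varepsilon^{1/4}$.

**Proposition 4.** *There is a $K$ such that, for large $\operatorname{Re}\lambda$ and all $\theta,\nu$, every solution of (5.4) in $\overline\Omega$ lies in $\Omega$ and has $\|\eta\|+\|w\|\lesssim\lambda^{-1.85}$. If $\theta=1$, then, uniformly in $\nu$,*
$$A_\pm=\pm2i\beta\pi^{-1/2}(u_1\varepsilon)^{1/4}\big(e^{\pm i(\alpha\lambda-7\pi/12)}+o(1)\big).\tag{5.5}$$

*Proof.* It suffices to take a sequence of solutions in $\overline\Omega$ with $\operatorname{Re}\lambda\to\infty$ and to prove the claims along a subsequence. We use a large number $M$, chosen after $K$. Implied constants may depend on $K$ but not on $M$. Constants called $C_0$ depend on neither.

Complex conjugation replaces $(\lambda,A_\pm)$ by $(\bar\lambda,\bar A_\mp)$ and preserves the problem. By this symmetry and parity, we need only treat $A_+$ and the half $x\ge0$ of $\Gamma$.

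**Step 1: first bounds.** Condition (a) and the maximum principle give, on $\mathbb S$,
$$|w|\lesssim m\lesssim\lambda^{1/12}p,\qquad|u|\big(|\sinh w|+|\cosh w-1|\big)\lesssim\varepsilon^{1/4}(\varepsilon+d_1)^{3/4}p.\tag{5.6}$$
By (c), $\eta$ is uniformly small and $|\nabla(u(e^\eta-1))|\lesssim\lambda^{-1.85}d_1^{-3}p$. Since $\lambda^{0.15}\varepsilon^{1/4}\asymp\lambda^{-1/60}$, we obtain
$$|f_*|\lesssim\lambda^{-1/60}(d_0^{-1}+d_1^{-2})p,\qquad|g|\lesssim d_1^{-2}p.\tag{5.7}$$

**Step 2: improvement of (c).** Let $s=Y-|\operatorname{Im}z|$. We claim that
$$|u|\big(|\sinh w|+|\cosh w-1|\big)\lesssim\lambda^{-2+1/12}s^{-2}p\le\lambda^{-1.89}s^{-2}e^{-b|x|}.\tag{5.8}$$
If $s\le2/\lambda$, this follows from (5.6). It also follows from (5.6) where $|w|>1$, because there $s\lesssim d_1\lesssim\varepsilon$. At all other points $|\cosh w-1|\le|\sinh w|$, and Cauchy's estimate gives $|w''|\lesssim\lambda^{1/12}s^{-2}p$. Since $|R|\lesssim s^{-2}p$, equation (5.4) proves the claim. In particular $\|w\|\lesssim\lambda^{-1.89}$.

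Now $N=ue^\eta(\cosh w-1)+O(u\eta^2)$. So $\phi=\Lambda N-JQ$ satisfies
$$|\phi''|\lesssim e^{-b|x|}\big(\lambda^{-1.89}s^{-2}+\lambda^{-3.7}(d_0d_1)^{-4}\big),$$
and $\|\phi\|+\|\phi'\|\lesssim\lambda^{-1.89}$ on the real line. Two vertical integrations give $[\phi]\lesssim\lambda^{-1.89}\log\lambda$. Lemma 3 then gives $[\eta]=o(\lambda^{-1.85})$.

**Step 3: the inner region.** Put $W_\lambda(\tau)=w(z_1+\varepsilon\tau)$. By (5.6) and (5.7), along a subsequence $\theta\to\theta_*$ and $W_\lambda\to W$ locally uniformly in $\operatorname{Im}\tau<0$. The limit solves (4.1) with parameter $\theta_*$. It satisfies $|W|\lesssim|\tau|^{-1/4}$ and $|\tau\sinh W|\lesssim(1+|\tau|)^{3/4}$.

On bounded sets,
$$(W_\lambda+\theta\log\tau)''=O(1)+O(\lambda^{-1/60}|\tau|^{-2}).$$
The last term contributes $O(\lambda^{-1/60}\log\lambda)$ after two vertical integrations. So $W_\lambda+\theta\log\tau$ converges to $W+\theta_*\log\tau$ uniformly on bounded sets, up to the image of $\Gamma$.

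Condition (b) passes to the limit, so Lemma 2 applies. On $\Gamma\cap\{|x-1|\le M\varepsilon\}$ it gives (a) with $C_0$ in place of $K$, and (b) with $\pi/3+o(1)$ in place of $2$.

**Step 4: factorization outside the inner region.** Let $\ell=u'/(4u)$ and $U_0=iB_+/(2\lambda)$. Define
$$U=w'+2i\lambda\omega\sinh\tfrac w2+\ell w-U_0,\qquad T=4\tanh\tfrac w4.$$
Direct differentiation gives
$$U'=\big(i\lambda\omega\cosh\tfrac w2+\ell\big)U+Z,\qquad T'+(i\lambda\omega+\ell)T=U_0+E,\tag{5.9}$$
where
$$\begin{aligned}Z={}&R-B_++i\lambda\omega\ell\big(2\sinh\tfrac w2-w\cosh\tfrac w2\big)+(\ell'-\ell^2)w\\&+\big(i\lambda(\omega\cosh\tfrac w2-1)+\ell+2(z-L)\big)U_0,\\ E={}&U\operatorname{sech}^2\tfrac w4-U_0\tanh^2\tfrac w4+\ell\big(T-w\operatorname{sech}^2\tfrac w4\big).\end{aligned}$$
Work in the first quadrant of $\mathbb S$, at points where $d_1\gtrsim M\varepsilon$. There $w$ is small, and
$$|\ell^{(j)}|\lesssim\frac{e^{-2\kappa x}}{(d_0d_1)^{j+1}}\quad(j=0,1),\qquad(1+|z-L|)|U_0|\lesssim\varepsilon^{1/4}p\,e^{-4\kappa|x-L|}.$$
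Since $e^{-2\kappa L}=\lambda^{-2}$, the last term of $Z$ is $O(\lambda^{3/5}p)$. Therefore
$$|Z|\lesssim Z_*:=p\big(\lambda^{3/5}+d_0^{-1}+d_1^{-2}\big)+e^{-2\kappa x}\Big(\frac{\lambda|\omega|m^3}{d_0d_1}+\frac m{(d_0d_1)^2}\Big).$$

Let $z\in\Gamma$ with $x\ge0$ and $|x-1|\ge M\varepsilon$. Join $z$ to the real axis by the segment $z+te^{-i\pi/4}$, on which $d_1\gtrsim M\varepsilon$. By (5.1), along this segment
$$\operatorname{Re}\Big(e^{-i\pi/4}\big(i\lambda\omega\cosh\tfrac w2+\ell\big)\Big)\ge\lambda|\omega|/2.$$
The logarithmic derivative of $Z_*/|\omega|$ is $O(1/(d_0d_1))$, which is at most $\lambda|\omega|/4$ for large $M$ and $\lambda$. At the real endpoint $U=O(\lambda p)$, and this value is damped by a factor exponentially small in $\lambda$. Integrating up to $z$ therefore gives $|U(z)|\lesssim Z_*/(\lambda|\omega|)$. Substituting in $E$, we obtain on this part of $\Gamma$
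$$|U_0+E|\lesssim d_0\qquad(x\le\tfrac12),\tag{5.10}$$
$$|\omega|^{1/2}|E|\lesssim\lambda^{-2/5}d_1^{-1/4}p+\varepsilon^{3/4}d_1^{-3/2}e^{-\kappa x}\qquad(x\ge\tfrac12).\tag{5.11}$$
In particular,
$$\int_{x\ge1/2,\ |x-1|\ge M\varepsilon}e^{bx/2}|\omega|^{1/2}|E|\,dx\lesssim\varepsilon^{1/4}\big(M^{-1/2}+o(1)\big).\tag{5.12}$$

**Step 5: left of the inner region.** Integrate the $T$-equation along $\Gamma$, starting from $T(ih)=0$. Its propagator from $z'$ to $z$ is
$$(\omega(z')/\omega(z))^{1/2}e^{-i\lambda(\zeta(z)-\zeta(z'))}.$$
For $0\le x'\le x\le1$ the exponential is bounded, by (5.1) and the boundedness of $\operatorname{Re}\zeta(1+ih)$. For $x\le\frac12$, (5.2) bounds it by a multiple of $\exp(-\lambda(x-x')^2/(C_0d_0(z)^2))$.

With (5.10) this gives $|T|\lesssim\lambda^{-1/2}d_0^2=o(m)$ for $x\le\frac12$. Then (5.12) gives $|T|\lesssim(M^{-1/2}+o(1))m$ up to $x=1-M\varepsilon$. This improves (a) and (b) on that interval.

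**Step 6: right of the inner region.** Let $a=\omega^{1/2}e^{i\lambda(\zeta-\zeta_1)}T$, so that
$$a'=\omega^{1/2}e^{i\lambda(\zeta-\zeta_1)}(U_0+E).$$
By Step 3 and Lemma 2, at $x=1+M\varepsilon$ we have
$$a=(u_1\varepsilon)^{1/4}\big(\Theta_{\theta_*}+o_M(1)+o(1)\big),$$
where $o_M(1)\to0$ as $M\to\infty$. By (5.3), $a\to0$ at $+\infty$.

The Gaussian concentrates near $x=L$, where $\lambda(\zeta-z-\zeta_\infty)\to0$. So the $U_0$ term integrates to $\frac i2A_+e^{-i\lambda\alpha}(1+o(1))$. Using (5.12), and letting first $\lambda$ and then $M$ tend to infinity, we get
$$A_+=2ie^{i\lambda\alpha}(u_1\varepsilon)^{1/4}\big(\Theta_{\theta_*}+o(1)\big).$$
This proves (5.5), and it gives (d) with $C_0$ in place of $K$.

For fixed large $M$, the same integration now gives $|a|\le C_0\varepsilon^{1/4}$. Hence $|w|\le C_0m$ for $1+M\varepsilon\le x\le L$. For $x\ge L$, integrate from $+\infty$ and use (5.3) and (5.11):
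$$|T|\le C_0\int_x^\infty e^{b(x'-x)/2}|U_0+E|\,dx'\le C_0\varepsilon^{1/4}p.$$
So (a) holds on all of $\Gamma$ with $C_0$ in place of $K$. Choosing $K>C_0$ completes the proof. ∎

### 5.3 Existence

Let $\mathcal G_0$ be defined like $\mathcal G$, with $u$ replaced by $1$ and $(1-x^2)_+$ by $e^{-z^2}$. It acts on $X_{\rm odd}$ by horizontal integration. Put $\tilde R=R-\lambda^2(u\sinh w-w)$. The solutions of (5.4) are the fixed points of
$$(\eta,w,A)\mapsto\Big(\theta\mathcal H^{-1}\big(\operatorname{sech}(\nu z)(\Lambda N-JQ)\big),\ \ \mathcal G_0\tilde R,\ \ A+\Big(\int_{\mathbb R}\tilde R\sin\lambda x\,dx,\ w(ih)\Big)\Big).$$
For fixed $\lambda$ and $\nu$ this is a compact homotopy in $\theta$. Indeed, $\Lambda$, $J$ and $\mathcal G_0$ each gain a derivative, and the arguments of $\mathcal H^{-1}$ and $\mathcal G_0$ decay at a rate greater than $b$.

At $\theta=0$ the map is odd, so its Leray–Schauder degree on $\Omega$ is odd by Borsuk's theorem. By Proposition 4 there are no fixed points on $\partial\Omega$. Hence (5.4) has a solution in $\Omega$ at $\theta=1$.

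## 6. Proof of Theorem C

Let $\nu\to0$ in the solutions just constructed. By Montel's theorem we obtain $(\tilde\eta,\tilde w,A)$ satisfying (5.5) and $\|\tilde\eta\|+\|\tilde w\|\lesssim\lambda^{-1.85}$. On the real line it solves (2.2), with $B_A$ added to the right side of the second equation. Thus $\tilde\eta=\eta(\tilde w)$, and
$$\tilde w=\mathcal G\big(g+f(\tilde w)+B_A\big),\qquad\iota\big(g+f(\tilde w)+B_A\big)=0.$$
Let $w$ solve (2.3). By (3.2), $\|w-\tilde w\|\lesssim\lambda^{-1}\|B_A\|$. Therefore
$$I(\lambda)=-\iota(B_A)+O(\lambda^{-1/2}\|B_A\|),\qquad\|B_A\|\lesssim\lambda^{1+1/50}\varepsilon^{1/4}|e^{-\lambda Y}|.$$
Insert (3.1) in $\iota(B_A)$. Near $x=L$ we may replace $u^{-1/4}\sin\lambda\zeta$ by $\sin\lambda(x+\zeta_\infty)$. The nonresonant terms are Fourier transforms of a Gaussian at $\pm2\lambda$, so they are negligible. Hence
$$\iota(B_A)=\lambda e^{-\lambda Y}\big(-i(A_+-A_-)+o(\varepsilon^{1/4})\big).$$
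By (5.5),
$$-i(A_+-A_-)=4\beta\pi^{-1/2}(u_1/|\lambda|)^{1/6}\big(\cos(\alpha\lambda-\tfrac{7\pi}{12})+o(1)\big).$$
Since $\cos(\alpha\lambda-\frac{7\pi}{12})=\sin(\alpha\lambda-\frac\pi{12})$, this proves Theorem C. ∎

## 7. Proof of Theorem B

We first treat the homogeneous case, with $\lambda$ real. Here
$$u=2\rho_0,\qquad g=\nabla\rho_0^2,\qquad N=\eta^2+w^2,\qquad Q=(u+2\eta)w.$$

### 7.1 The tail of the profile

**Lemma 5.** *For $x\ge1$,*
$$\rho_0(x)\le\rho_0(x-1)^2\le C^x\rho_0(x),\qquad|\rho_0^{(j)}(x)|\le C_j^{\,x}\rho_0(x).$$
*The function $g/u$ and its derivatives grow at most exponentially, and $g/u$ is unbounded.*

*Proof.* The first inequality follows from $\rho_0=\Lambda\rho_0^2$ and monotonicity. As in [18], it gives doubly exponential decay. The same equation gives $\rho_0(x)\ge\rho_0(x-\frac12)^2/8$.

Put $a=|\rho_0'|/\rho_0$. Splitting the integral $\rho_0'=\Lambda(\rho_0^2)'$ at $x-\frac12$ gives
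$$a(x)\le2\sup_{[x-1,\,x-1/2]}a+8.$$
So $a\le a_*:=C4^x$ on $[0,x]$, where we take $C\ge1$. Consequently
$$\rho_0(x)\ge\int_0^{1/a_*}t\,\rho_0(x-1+t)^2dt\gtrsim a_*^{-2}\rho_0(x-1)^2.$$
The bounds on higher derivatives follow by induction from $\rho_0''=\Delta\rho_0^2$. They imply the growth bounds for $g/u$.

If $g/u$ were bounded, we would have $\rho_0''\le C\rho_0$ for $x\ge1$. Multiplying by $-\rho_0'$ and integrating to infinity would give $\rho_0'^2\le C\rho_0^2$. This contradicts doubly exponential decay. ∎

### 7.2 The reduction

Write $\preceq$ for $\lesssim$ up to a fixed power of $\log\lambda$. Choose $x_*>0$ with $\rho_0(x_*)=\lambda^{-2}$. Then $x_*=O(\log\log\lambda)$, so $C^{x_*}\preceq1$ for every $C$. In this section let $m=\min(u^{-1/4},\lambda^{1/2})$. By Lemma 5, $m(x)\rho_0(|x|-1)\lesssim1$.

Choose $x_0\in(0,x_*)$ with $\rho_0(x_0)=\lambda^{-2}(\log\lambda)^q$, where $q$ is large and fixed. By Lemma 5, the LG error $\lambda^{-1}\int_0^{x_0}u^{-1/4}|(u^{-1/4})''|$ tends to zero, and so does $\sup_{[0,x_0]}\lambda^{-1}u^{-3/2}|u'|$. So for solutions of $y''+\lambda^2uy=0$, the quantity $\lambda^2u^{1/2}y^2+u^{-1/2}y'^2$ varies by a bounded factor on $[0,x_0]$. Beyond $x_0$, the energy $y'^2+\lambda^2uy^2$ is nonincreasing and $\lambda^{1/2}\preceq m$. Therefore, for $0\le x\le x'$,
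$$|\gamma(x)|\preceq(1+x)m(x),\qquad|k(x,x')|\preceq\lambda^{-1}(1+x'-x)m(x)m(x').$$
Hence, for odd $\phi$,
$$|\iota(\phi)|\preceq\|m\phi\|,\qquad\|\mathcal G\phi\|\preceq\lambda^{-1/2}\|m\phi\|.\tag{7.1}$$
Let $w_1$ be $g/(\lambda^2u)$, cut off smoothly between $|x|=x_*$ and $|x|=x_*+1$. Lemma 5 gives $\|w_1\|+\|w_1''+\lambda^2uw_1-g\|\preceq\lambda^{-2}$. So $\|\mathcal Gg\|\preceq\lambda^{-2}$.

The identity $\mathcal H^{-1}\phi=\phi+\Lambda(u\mathcal H^{-1}\phi)$ gives $\|m\mathcal H^{-1}\phi\|\lesssim\|m\phi\|$. Also $\|mJ(uw)\|\lesssim\|w\|$ for odd $w$. So on the ball $\|w\|\le\lambda^{-1.98}$, the first equation of (2.3) defines $\eta(w)$, with $\eta(0)=0$ and $w\mapsto m\eta(w)$ uniformly Lipschitz.

Since $f=\nabla(u\eta+N)-\Delta Q-2\lambda^2\eta w$, the map $w\mapsto mf$ has size $O(\lambda^{-1.96})$ and Lipschitz constant $O(\lambda^{0.02})$ on this ball. By (7.1), system (2.3) is a contraction. It defines a continuous function
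$$I(\lambda)=\iota(g)+O(\lambda^{-1.9}).\tag{7.2}$$

### 7.3 Sign changes

**Lemma 6.** *The function $I$ takes both positive and negative values on every half-line $(\lambda_0,\infty)$.*

*Proof.* Let $\mathcal A=-u^{-1}\partial_x^2$ be the self-adjoint operator on $L^2(\mathbb R_+,u\,dx)$ with form $\int y'^2$ and form domain $\{y(0)=0,\ y'\in L^2\}$. It has compact resolvent because $\int_0^\infty xu<\infty$. Let its eigenvalues be $\lambda_n^2$. Its eigenfunctions are $\gamma_n=\gamma|_{\lambda=\lambda_n}$, and they satisfy $\gamma_n'(\infty)=0$. For large $n$ and $\lambda$,
$$\int_0^\infty u\gamma_n^2\gtrsim1,\qquad\sup|\gamma_n|\lesssim\lambda_n^{0.6},\qquad\#\{n:\lambda_n\le\lambda\}\preceq\lambda.\tag{7.3}$$
The first bound follows from the LG approximation on $[0,1]$. The second follows from the bound on $\gamma$ in Section 7.2, using $\gamma_n'(x)=\lambda_n^2\int_x^\infty u\gamma_n$ for $x\ge x_*$. For the third, functions that vanish on a sufficiently fine grid of $O(\lambda x_*)$ points in $[0,x_*+1]$ have Rayleigh quotient above $\lambda^2$. The min–max principle then gives the count.

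Suppose that $I\ge0$ for all large $\lambda$. The case $I\le0$ is the same. Subtract from $g/u$ a smooth, odd, compactly supported function, so as to obtain a function $y\in L^2(u\,dx)$ that vanishes on $[0,1]$. The subtracted function lies in the domain of $\mathcal A$, so its coefficients in the basis $(\gamma_n)$ are $O(\lambda_n^{-2})$. By (7.2) and (7.3),
$$y=\sum a_n\gamma_n,\qquad a_n\ge-C\lambda_n^{-1.9}.$$

Choose an even Schwartz function $\psi\ge0$ that is positive on $[1,2]$ and has compactly supported Fourier transform. The operator $\psi(\sqrt{\mathcal A}/R)$ is a superposition of the operators $\cos(t\sqrt{\mathcal A})$ with $|t|\lesssim1/R$. By finite propagation speed, $\psi(\sqrt{\mathcal A}/R)y$ vanishes near $0$ when $R$ is large. Differentiating at $0$ gives
$$\sum a_n\lambda_n\psi(\lambda_n/R)=0.$$
By (7.3), the negative terms sum to $O(R^{0.2})$. The positive terms must do the same. Hence
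$$\sum_{R\le\lambda_n\le2R}|a_n|\sup|\gamma_n|\lesssim R^{-0.8}R^{0.6}.$$
Summing over dyadic $R$ shows that $y$ is bounded. This contradicts Lemma 5. ∎

### 7.4 Conclusion

By Lemma 6 there are disjoint compact $\lambda$-intervals, tending to infinity, at whose endpoints $I$ has strictly opposite signs. Let $J_n$ be the corresponding $\mu$-intervals under $\lambda^2=4(1+1/\mu)$.

For $F=r+r^2$ and speed $c$, divide $\rho$ and $w$ by $c^2/2$. This turns (2.1) into the same system with $v=1$ and force $\epsilon r+r^2$, where $\epsilon=2/c^2$. Relative to the homogeneous case, $N$ gains the term $\epsilon(\rho_0+\eta)$ and $Q$ gains the term $\epsilon w$.

On each fixed $J_n$ these terms are an $O(\epsilon)$ Lipschitz perturbation of the contraction in Section 7.2. For small $\epsilon$, the fixed point therefore persists, and the perturbed function $I$ is continuous and still changes sign on $J_n$. Each of its zeros gives a solution of (2.1) in $C_b$ close to $(\rho_0,0)$. Undoing the scaling gives a solitary wave of speed $c$. ∎
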